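# Mazur's rotations problem for Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a separable real or complex Banach lattice whose isometry group acts transitively on the unit sphere is a Hilbert space. No rearrangement invariance, reflexivity or order continuity is assumed. It follows that every microtransitive Banach lattice, separable or not, is a Hilbert space. The proof starts from the observation of Kalton and Randrianantoanina that evaluating an isometry at a point produces a Flinn pair.

## 1. Introduction

Throughout, an *isometry* is a surjective linear isometry, and $\operatorname{Iso}(X)$ is the isometry group of $X$. A Banach space is *transitive* if $\operatorname{Iso}(X)$ acts transitively on its unit sphere, and *almost transitive* if the orbits in the sphere are dense. Mazur's rotations problem, recorded in Banach's book [1], asks whether every separable transitive Banach space is a Hilbert space. See [2, 5] for surveys. We solve the problem for Banach lattices.

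**Theorem A.** *Let $X$ be a separable real or complex Banach lattice. If the real-linear isometries of $X$ act transitively on its unit sphere, then $X$ is a Hilbert space.*

Separability cannot be dropped, and transitivity cannot be weakened to almost transitivity. Indeed, for $1\le p<\infty$, $p\ne2$, there are nonseparable transitive $L_p$-spaces, and the sphere of $L_p[0,1]$ consists of exactly two orbits, both dense [5, Section 1]. Theorem A concerns lattice norms. It does not settle Mazur's problem for arbitrary Banach spaces.

A space is *microtransitive* if for every $\varepsilon>0$ there is $\delta>0$ such that, for unit vectors with $\|x-y\|<\delta$, some isometry $T$ satisfies $Tx=y$ and $\|T-I\|<\varepsilon$. It is asked in [4, 5] whether such a space must be a Hilbert space; see also [3]. The answer is known to be positive for $L_p(\mu)$-spaces [4, Theorem 3.1].

**Corollary B.** *Every microtransitive Banach lattice is a Hilbert space.*

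### Previous results

The finite-dimensional case of the rotations problem is due to Mazur. Two kinds of results bear on infinite-dimensional lattices.

The first kind assumes a rank-one projection with good properties. Kalton and Wood [10] treated complex spaces with a rank-one hermitian projection. Skorik and Zaidenberg [15] treated real spaces with an isometric reflection. Randrianantoanina [14] proved that a real almost transitive space of dimension at least three with a 1-complemented hyperplane is a Hilbert space. Talponen [16] obtained convex-transitive versions under additional hypotheses. These results cover lattices with an atom, but an atomless lattice need not have such a projection.

The second kind describes all isometries of a particular class of spaces. For non-Hilbertian rearrangement-invariant spaces, isometries are weighted composition operators. This is due to Zaidenberg [17] in the complex case and to Kalton and Randrianantoanina [9] for real spaces on $[0,1]$. Guo and Huang [8] recently treated real order-continuous spaces over atomless localizable measures. Randrianantoanina [13] described the isometries of Hilbert-space-valued rearrangement-invariant spaces. In these classes isometries preserve the property of having full support, which rules out transitivity. Almost transitivity of concrete function spaces is studied in [7].

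To my knowledge, Theorem A is new even for reflexive real Köthe function spaces on $[0,1]$.

### The method

We use the key idea of [13], which originates in [9]. If $\psi$ norms $u$ and $T$ is an isometry, then
$$(Tu)(\omega)\,\big((T^*)^{-1}\psi\big)(\omega)\ge0\quad\text{for almost every }\omega .$$
Thus the two evaluation functionals at $\omega$ form a *Flinn pair*. In [9, 13], rearrangement invariance is then used to analyse such pairs on finite-dimensional sublattices.

We replace rearrangement invariance by a symmetry that is always available. A Flinn pair can be modified by sign changes in both the domain and the range of $T$. Sign changes in the range, localized at $\omega$, act in the limit as a single reflection. If infinitely many disjoint vectors have images that do not vanish at $\omega$, the resulting reflection group forces the two functionals to be proportional (Sections 3–5).

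In a separable transitive lattice, a Baire argument supplies many such isometries, and the proportionality passes to all isometries (Section 6). It forces a fibrewise Hilbertian structure on the norm, and transitivity leaves room for only one fibre (Section 7).

## 2. A function-space model

In Sections 2–6, $X$ is an infinite-dimensional separable real Banach lattice. Transitivity is first used in Section 6. Standard facts on lattices and vector measures can be found in [11] and [6].

Choose a quasi-interior point $e\ge0$ of norm one, so that $x\wedge ne\to x$ for every $x\ge0$. By Kakutani's theorem, the dense ideal generated by $e$ is a space $C(K)$, with $e=1$. Restriction to $C(K)$ identifies $X^*$ with an order ideal in the space of Radon measures on $K$.

Choose a positive $\mu_0\in X^*$ with $\mu_0(e)=\|\mu_0\|=1$. Extend it to a maximal family $(\mu_\alpha)$ of mutually singular probability measures belonging to $X^*$. Let $(\Omega,\mu)$ be the disjoint union of the probability spaces $\Omega_\alpha=(K,\mu_\alpha)$, which we call *pieces*.

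Measurability and "almost everywhere" are understood piece by piece. By a *$\sigma$-finite set* we mean a countable union of pieces. Functions on a subset of $\Omega$ are extended by zero.

By maximality and the Lebesgue decomposition, every element of $X^*$ is a countable sum $\sum\psi_\alpha\mu_\alpha$. Hence $X^*$ is identified with an order ideal
$$Z\subset L_1(\Omega),$$
which we equip with the norm of $X^*$. It contains every $L_\infty(\Omega_\alpha)$. Each element of $Z$ vanishes outside a $\sigma$-finite set, and each $\sigma$-finite set is the support of a positive element of $Z$.

Let $E$ be the space of measurable functions $u$ such that
$$\|u\|_E=\sup\Big\{\int|u\psi|\,d\mu:\ \|\psi\|_Z\le1\Big\}<\infty .$$
The pairing $\langle u,\psi\rangle=\int u\psi\,d\mu$ embeds $E$ isometrically in $X^{**}$. We have $\|u\|_E\le\|u\|_\infty$, and elements of $E$ are integrable on each piece. By Fatou's lemma, the unit ball of $E$ is closed under a.e. convergence of sequences.

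Each inclusion $C(K)\to L_1(\Omega_\alpha)$ extends to a continuous lattice homomorphism on $X$ with dense range. In particular, $L_1(\Omega_\alpha)$ is separable. These maps represent each $x\in X$ as a function on $\Omega$, and monotone convergence gives $\psi(x)=\int x\psi\,d\mu$. Thus $X$ is a closed sublattice of $E$ with the same norm, and $e$ is the constant function $1$.

Call a bounded operator $S$ on $E$ *admissible* if there is a bounded operator $S^*$ on $Z$ with $\langle Su,\psi\rangle=\langle u,S^*\psi\rangle$. Admissible operators form an algebra. It contains multiplication by each $h\in L_\infty(\Omega)$, which we also denote by $h$.

**Lemma 2.1.** *If $T$ is a bounded operator on $X$, then $T^{**}E\subset E$. Thus $T$ extends to an admissible operator, again denoted by $T$.*

*Proof.* Fix $u\in E$ and put $\Phi=T^{**}u$. We first show that $A\mapsto\Phi(\chi_A\psi)$ is countably additive for each $\psi\in Z$.

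Let $A$ be the union of disjoint sets $A_n$, and put $\xi_n=T^*(\chi_{A_n}\psi)$. The finite sums $\sum\pm\xi_n$ are bounded in $Z$, hence in $L_1((1+|u|)\mu)$. This space contains no copy of $c_0$, so $\sum\xi_n$ converges in it. Testing against $C(K)$, which separates the points of $L_1(\Omega)$, shows that the sum is $T^*(\chi_A\psi)$. Integrating against $u$ proves countable additivity.

The Radon–Nikodym theorem now gives a measurable $v$ with $\Phi(g)=\int vg\,d\mu$ whenever $g$ is bounded and supported in one piece. The support of any $\psi\in Z$ splits into countably many sets, each inside a piece, on which $\psi$ is bounded. Countable additivity applied to $|\psi|\operatorname{sgn}v$ gives $\int|v\psi|\le\|\Phi\|\|\psi\|$. Applied to $\psi$, it gives $\Phi(\psi)=\int v\psi$. Hence $\Phi=v\in E$. ∎

**Lemma 2.2.** *Let $S$ be admissible.*

*(a) For $u\in E$ and $\psi\in Z$, the maps $h\mapsto\psi\,S(hu)$ and $h\mapsto u\,S^*(h\psi)$ send the unit ball of $L_\infty(\Omega)$ to uniformly integrable subsets of $L_1(\Omega)$. They send bounded a.e. convergent sequences to norm convergent sequences.*

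*(b) For each $\sigma$-finite set $N$ there is a $\sigma$-finite set $M$ such that*
$$\chi_NS=\chi_NS\chi_M,\qquad S^*\chi_N=\chi_MS^*\chi_N .$$
*Every larger $M$ has the same property.*

*Proof.* (a) For $g\in L_\infty(\Omega)$ we have $\int g\psi\,S(hu)=\int hu\,S^*(g\psi)$. So the first map is weak\*-to-weak continuous, and the image of the ball is weakly compact, hence uniformly integrable. By the Orlicz–Pettis theorem, $A\mapsto\psi S(\chi_Au)$ is norm countably additive. The last assertion is the bounded convergence theorem for this vector measure. The second map is treated in the same way.

(b) Choose a countable algebra generating the measure algebra of each piece of $N$. Let $M$ contain the supports of all $S^*\chi_B$ with $B$ in these algebras. If $v\in E$ vanishes on $M$, then $\int_BSv=0$ for all such $B$, so $Sv=0$ on $N$. This proves the first identity. The second is its adjoint. ∎

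By (a), if $u_k\to u$ a.e. and the sequence is dominated by an element of $E$, then $Su_k\to Su$ in $L_1$ of each piece. The same holds for $S^*$ on $Z$.

### Norming pairs

A *sign* is a measurable function with values $\pm1$. Let $\mathcal G$ be the group of admissible isometries of $E$ generated by $\operatorname{Iso}(X)$ and the signs. For $T\in\mathcal G$, put $T^\sharp=(T^*)^{-1}$.

For $p=(u,\psi)$ and $p'=(u',\psi')$ in $E\times Z$, and $h\in L_\infty(\Omega)$, write
$$Tp=(Tu,T^\sharp\psi),\qquad hp=(hu,h\psi),$$
$$[p,p']=u\psi'-u'\psi,\qquad \sigma(p,p')=\int[p,p']\,d\mu .$$
Then $\sigma(Tp,Tp')=\sigma(p,p')$ and $\sigma(hp,p')=\sigma(p,hp')$.

Let $\Pi$ be the set of *norming pairs*, that is, pairs with $\langle u,\psi\rangle=\|u\|_E\|\psi\|_Z$. It is $\mathcal G$-invariant. Since $\int|u\psi|\le\|u\|_E\|\psi\|_Z$, a norming pair satisfies $u\psi\ge0$ a.e. This gives the basic inequality
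$$(Tu)(T^\sharp\psi)\ge0\quad\text{a.e.}\qquad\big(T\in\mathcal G,\ (u,\psi)\in\Pi\big).\tag{1}$$

**Lemma 2.3.** *Let $T\in\mathcal G$ and let $A,D$ be measurable sets. If $\chi_DT^\sharp\chi_A=0$, then $\chi_DT\chi_A=0$.*

*Proof.* Put $P=\chi_A$ and $Q=T^{-1}\chi_DT$. By duality, the hypothesis gives $PQ=0$. The operators $U=I-2P$ and $V=I-2Q$ are isometries, and $PQ=0$ gives $VUVU=I-4QP$. Since $(QP)^2=0$, the $n$th power of this isometry is $I-4nQP$. Hence $QP=0$. ∎

## 3. Recovering the diagonal of an operator

Fix a piece $W$. Choose successively finer finite partitions $\pi_k$ of $W$ that generate its measure algebra. Let $\mathcal B$ be the countable algebra formed by finite unions of their cells. For admissible $S$, put
$$\Delta_kS=\sum_{B\in\pi_k}\chi_BS\chi_B .$$
This is the average of $\eta S\eta$ over all $\eta=\sum_{B\in\pi_k}\pm\chi_B$. In particular, $\|\Delta_kS\|\le\|S\|$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

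**Lemma 3.1.** *There is a linear map $S\mapsto d(S)\in L_\infty(W)$, with $d(I)=1$ and $|d(S)|\le\|S\|$, such that*
$$(\Delta_kS)u\to d(S)u,\qquad(\Delta_kS)^*\psi\to d(S)\psi$$
*weakly in $L_1(W)$ along $\mathcal U$, for all $u\in E$ and $\psi\in Z$.*

*Proof.* Define $\beta(u,\psi)=\lim_{\mathcal U}\langle(\Delta_kS)u,\psi\rangle$. This bilinear form has norm at most $\|S\|$ and depends only on the restrictions of $u,\psi$ to $W$.

By Lemma 2.2(a) and the averaging formula, the sequences $\psi(\Delta_kS)u$ and $u(\Delta_kS)^*\psi$ are uniformly integrable on $W$. Therefore $\beta$ is continuous in each variable under dominated a.e. convergence.

For $B\in\mathcal B$ we have $\beta(\chi_Bu,\psi)=\beta(u,\chi_B\psi)$. By the continuity just proved, $\beta(hu,\psi)=\beta(u,h\psi)$ for all bounded $h$. Also, the functional $g\mapsto\beta(\chi_W,g)$ on $L_\infty(W)$ is represented by some $d\in L_1(W)$. It follows that
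$$\beta(u,\psi)=\int_Wd\,u\,\psi\,d\mu\tag{2}$$
for bounded $u,\psi$ on $W$.

Let $D=\{|d|\ge\|S\|+\delta\}$, where $\delta>0$. In (2), take $u=\chi_D\operatorname{sgn}d$ and take the supremum over bounded $\psi\ge0$ on $W$ with $\|\psi\|_Z\le1$. We get $(\|S\|+\delta)\|\chi_D\|_E\le\|S\|\|\chi_D\|_E$, so $D$ is null. Thus $|d|\le\|S\|$, and truncation extends (2) to all $u\in E$ and $\psi\in Z$.

Put $d(S)=d$. The convergence assertions follow from (2), because $L_\infty(W)\subset E\cap Z$. Linearity and $d(I)=1$ are clear. ∎

We shall use the following observation twice. Let $\nu$ be a bounded, finitely additive map from a countable algebra of sets into $L_1(W;\mathbb R^n)$. After choosing representatives, $\nu_\omega(B)=\nu(B)(\omega)$ is finitely additive for almost every $\omega$. For any sequence $(\kappa_k)$ of finite partitions in the algebra,
$$\liminf_k\sum_{B\in\kappa_k}|\nu_\omega(B)|^2<\infty\quad\text{for a.e. }\omega.\tag{3}$$
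Indeed, the sums $\sum_{B\in\kappa_k}\pm\nu(B)$ are uniformly bounded in $L_1$. By Khintchine's inequality, so are the square functions $(\sum_{B\in\kappa_k}|\nu(B)|^2)^{1/2}$. Fatou's lemma gives (3).

The next lemma turns the weak limits of Lemma 3.1 into pointwise approximations. The rounding argument is of the kind used to prove the Lévy–Steinitz theorem.

**Lemma 3.2.** *Let $S_1,\dots,S_n$ be admissible, $u\in E$ and $\psi\in Z$. On $W$, define the $\mathbb R^{2n}$-valued functions*
$$\nu(B)=\big(S_i(\chi_Bu),\,S_i^*(\chi_B\psi)\big)_{i\le n},\qquad b=\big(d(S_i)u,\,d(S_i)\psi\big)_{i\le n}.$$
*For almost every $\omega\in W$, the vector $b(\omega)$ lies in the closure of $\{\nu_\omega(B):B\in\mathcal B\}$.*

*Proof.* Let $B_k(\omega)$ be the cell of $\pi_k$ containing $\omega$, and put $b_k(\omega)=\nu_\omega(B_k(\omega))$. By Lemma 3.1, $b$ lies in the weak closure of every tail of $(b_k)$. Mazur's lemma gives successive finite intervals $I_1<I_2<\cdots$ of integers and convex combinations
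$$c_j=\sum_{k\in I_j}\lambda_kb_k\longrightarrow b\quad\text{a.e.}$$

Fix $\omega$ at which this convergence holds, $\nu_\omega$ is additive, and the lower limit in (3) for $(\pi_k)$ is less than some finite $L$. Put
$$g_j=\sum_{k\in I_j}\lambda_k\chi_{B_k(\omega)}.$$
Then $0\le g_j\le1$ and $c_j(\omega)=\int g_j\,d\nu_\omega$. The sets
$$D_j=\{0<g_j<1\}\subset B_{\min I_j}(\omega)\setminus B_{\max I_j}(\omega)$$
are pairwise disjoint.

Given $J$, choose $k\ge\max I_{2J}$ with $\sum_{C\in\pi_k}|\nu_\omega(C)|^2\le L$. For some $j$ with $J<j\le2J$, the cells contained in $D_j$ contribute at most $L/J$ to this sum.

Form a random set $B$ by including each cell $C\in\pi_k$ independently, with probability equal to the value $g_j(C)$ of $g_j$ on $C$. Then
$$\mathbb E|\nu_\omega(B)-c_j(\omega)|^2=\sum_{C\in\pi_k}g_j(C)(1-g_j(C))|\nu_\omega(C)|^2\le L/J .$$
So some $B\in\mathcal B$ satisfies $|\nu_\omega(B)-c_j(\omega)|^2\le L/J$. Let $J\to\infty$. ∎

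## 4. Two lemmas on reflections

For a unit vector $a$ in a Euclidean space, let $r_ax=x-2(x,a)a$. The first lemma is of a classical type; compare [15].

**Lemma 4.1.** *Let $e_1,\dots,e_n$ be an orthonormal basis of $\mathbb R^n$, where $n\ge3$. Let $a$ be a unit vector with all coordinates nonzero and $|(a,e_1)|<\cos(2\pi/5)$. Then $r_a,r_{e_1},\dots,r_{e_n}$ generate a dense subgroup of $O(n)$.*

*Proof.* Let $\Gamma$ be the closure of the generated group. Call a unit vector $b$ a *root* if $r_b\in\Gamma$. The set of roots is $\Gamma$-invariant. If every unit vector of a subspace $V$ is a root, then $\Gamma$ contains $O(V)$, acting trivially on $V^\perp$.

First take the three-dimensional space $V=\operatorname{span}(a,e_1,e_2)$. Let $\Gamma_V\subset O(V)$ be the closed group generated by $r_a,r_{e_1},r_{e_2}$. An invariant subspace either contains or is orthogonal to each of these three roots. Since $a$ is orthogonal to neither $e_1$ nor $e_2$, the action is irreducible.

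The image of $\Gamma_V$ under $g\mapsto(\det g)g$ is therefore a closed irreducible subgroup of $SO(3)$. By the classification of closed subgroups of $SO(3)$, it is either $SO(3)$ or the rotation group of a regular polyhedron. In the latter groups every element has order at most five. But $r_ar_{e_1}$ is a rotation through an angle strictly between $4\pi/5$ and $\pi$, so its order exceeds five. Hence the image is $SO(3)$. Taking commutators gives $SO(V)\subset\Gamma_V$, and so $\Gamma_V=O(V)$.

Now suppose that all unit vectors of a subspace $V$ are roots, where $\dim V\ge2$, and that $b\notin V\cup V^\perp$ is a root. We show that all unit vectors of $V'=V+\mathbb Rb$ are roots.

Let $w$ be a unit normal to $V$ in $V'$. Define the latitude of a unit vector $x\in V'$ as $\arcsin|(x,w)|$. Since $O(V)\subset\Gamma$, whether $x$ is a root depends only on its latitude. If a root $x$ has latitude $\beta\in(0,\pi/2)$, then $r_xv$ is a root for each unit $v\in V$. The numbers $|(r_xv,w)|=2|(v,x)|\sin\beta$ fill $[0,\sin2\beta]$. So the set of latitudes of roots contains an interval $[0,\beta_0]$ with $\beta_0>0$, and it contains $2\beta$ whenever it contains $\beta\le\pi/4$. It is therefore $[0,\pi/2]$.

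Adjoining $e_3,\dots,e_n$ in turn completes the proof, since none of them is orthogonal to $a$. ∎

We also need an elementary remark. Let $F,G$ be linear functionals on a real vector space. Then
$$F\ne0\ \text{ and }\ F(h)G(h)\ge0\text{ for all }h\quad\Longrightarrow\quad G\in\mathbb RF.\tag{4}$$
To see this, let $F(h)=0$ and $F(h_0)=1$. Then $t(G(h)+tG(h_0))\ge0$ for all $t$, so $G(h)=0$.

Let $\mathcal A$ be an algebra of sets and $\mathcal S$ the space of real $\mathcal A$-simple functions. Let $m$ be a finitely additive probability on $\mathcal A$, regarded also as a functional on $\mathcal S$. Define the involution
$$\rho h=h-2m(h)1 .$$

**Lemma 4.2.** *Suppose that $\Lambda\subset\mathcal S$ contains $1$ and is invariant under $\rho$, under scalar multiplication, and under multiplication by signs in $\mathcal S$. Suppose also that its intersection with each finite-dimensional subspace is closed.*

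*Let $F,G$ be linear functionals on $\mathcal S$ with $F(h)G(h)\ge0$ for $h\in\Lambda$. Assume that for every $\delta>0$ there are eleven disjoint sets $C\in\mathcal A$ with $0<|F(\chi_C)|<\delta$. Then $G\in\mathbb RF$.*

*Proof.* If $m(C)=0$ and $\varepsilon=1-2\chi_C$, a direct computation shows that the map $\tau_C=\rho\varepsilon\rho\varepsilon$ satisfies
$$\tau_C^kh=h+4k\,m(h)\chi_C\qquad(k\in\mathbb Z).\tag{5}$$
These maps preserve $\Lambda$.

*Case 1: there are eleven disjoint sets of positive $m$-mass.* By (4), it suffices to prove $\Lambda=\mathcal S$.

Every finite partition has a refinement $\kappa$ with at least eleven cells of positive mass. Fix such a $\kappa$. Let $\mathcal S_\kappa$ be the space of $\kappa$-measurable functions, and let $\Gamma$ be the group generated on it by $\rho$ and the $\kappa$-measurable signs.

Write $\bar h$ for the restriction of $h$ to the cells of positive mass. These restrictions form a Euclidean space $V$ with inner product $m(hh')$. On $V$, the group $\Gamma$ acts as the group generated by the coordinate reflections and $r_{\bar1}$. The coordinates of $\bar1$ in the normalized coordinate basis are the numbers $\sqrt{m(C)}$. One of them is at most $1/\sqrt{11}<\cos(2\pi/5)$. By Lemma 4.1, the image of $\Gamma$ is dense in $O(V)$. Consequently $\{\bar h:h\in\Lambda\cap\mathcal S_\kappa\}$ is dense in $V$.

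Let $h\in\Lambda\cap\mathcal S_\kappa$ with $\bar h\ne0$, and let $C$ be a cell of mass zero. Every $\gamma\in\Gamma$ sends $\chi_C$ to $\pm\chi_C$. Hence
$$\gamma^{-1}\tau_C^k\gamma h=h\pm4k\,m(\gamma h)\chi_C\in\Lambda .$$
The numbers $m(\gamma h)$ are dense in an interval about zero. So $h+\mathbb R\chi_C\subset\Lambda$. We may therefore change $h$ arbitrarily on the cells of mass zero. Thus $\Lambda\cap\mathcal S_\kappa$ is dense in $\mathcal S_\kappa$, and being closed it equals $\mathcal S_\kappa$.

*Case 2: there are no eleven disjoint sets of positive mass.* Then for every $\delta>0$ there is a set $C$ with $m(C)=0$ and $0<|F(\chi_C)|<\delta$. Fix one such set $C_0$, and put $c=G(\chi_{C_0})/F(\chi_{C_0})$.

If $m(C)=0$, then $1+4k\chi_C+4l\chi_{C_0}\in\Lambda$ for all integers $k,l$, by (5). Scaling and taking limits gives $\operatorname{span}(\chi_C,\chi_{C_0})\subset\Lambda$. By (4), $G(\chi_C)=cF(\chi_C)$.

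Let $\varepsilon\in\mathcal S$ be any sign and let $m(C)=0$. Applying (5) to $C\cap\{\varepsilon=1\}$ and $C\cap\{\varepsilon=-1\}$ shows that $1+4k\varepsilon\chi_C\in\Lambda$. Hence $\varepsilon+4k\chi_C\in\Lambda$, and
$$(F(\varepsilon)+t)(G(\varepsilon)+ct)\ge0\qquad\text{for }t\in4F(\chi_C)\mathbb Z .$$
As $C$ varies, these values of $t$ are dense in $\mathbb R$. The first factor changes sign at $t=-F(\varepsilon)$, so $G(\varepsilon)=cF(\varepsilon)$. Since signs span $\mathcal S$, we get $G=cF$. ∎

## 5. From Flinn's inequality to an identity

Every infinite-dimensional Banach lattice contains an infinite disjoint sequence of nonzero vectors. Fix such a sequence $(z_n)$ in $X$.

**Proposition 5.1.** *Let $T\in\mathcal G$, and let $W$ be a piece on which $Tz_n\ne0$ a.e. for every $n$. Let $M$ be a measurable set with $\chi_WT=\chi_WT\chi_M$. Suppose that $p=(u,\psi)\in\Pi$ and $|u|+|\psi|>0$ a.e. on $M$. Then*
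$$[Thp,\,Th'p]=0\quad\text{a.e. on }W\qquad(h,h'\in L_\infty(\Omega)).$$

*Proof.* By bilinearity and uniform approximation, we may assume that $h,h'$ are indicator functions.

*Step 1: choice of a countable algebra.* Put $A_n=M\cap\{z_n\ne0\}$, choosing representatives so that these sets are disjoint. For fixed $n$, consider the sets
$$\{\omega\in W:(T\chi_Cp)(\omega)\ne(0,0)\},\qquad C\subset A_n\text{ measurable}.$$
Choose countably many of them whose union has the largest possible measure. Let $D$ be the complement of this union in $W$. We claim that $D$ is null.

By maximality, $\chi_DT(\chi_Cu)=0$ and $\chi_DT^\sharp(\chi_C\psi)=0$ for every measurable $C\subset A_n$. Put $A'=A_n\cap\{u\ne0\}$ and $A''=A_n\setminus A'$. Then $\psi\ne0$ a.e. on $A''$.

Every element of $E$ supported in $A'$ is a dominated a.e. limit of bounded multiples of $\chi_{A'}u$. Likewise, every element of $Z$ supported in $A''$ is such a limit of bounded multiples of $\chi_{A''}\psi$. Lemma 2.2(a) therefore gives
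$$\chi_DT\chi_{A'}=0,\qquad\chi_DT^\sharp\chi_{A''}=0 .$$
By Lemma 2.3, $\chi_DT\chi_{A_n}=0$. Thus $\chi_DTz_n=\chi_DT\chi_Mz_n=0$, and $D$ is null.

Let $\mathcal A$ be a countable algebra on $\Omega$ that contains all the chosen sets $C$, for all $n$, and makes $h,h'$ measurable. Let $\mathcal S$ be its space of simple functions.

*Step 2: the cone of Flinn multipliers.* Take $\mathcal B$ and $d$ from Section 3. Let $\Pi_0\subset\Pi$ be the orbit of $p$ under the countable group generated by the signs in $\mathcal S$ and the isometries
$$V_B=T^{-1}(1-2\chi_B)T,\qquad B\in\mathcal B .$$
For $q=(v,\xi)\in\Pi_0$, $g\in\mathcal S$ and $\omega\in W$, put
$$F_q(g)=T(gv)(\omega),\qquad G_q(g)=T^\sharp(g\xi)(\omega),\qquad m(g)=d(TgT^{-1})(\omega).$$
Precisely, we choose representatives for the countably many indicators $g$, discard a null set so that finite additivity holds, and extend linearly. Below we discard only countably many further null sets.

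By Lemma 3.1, $m(1)=1$ and $|m(\varepsilon)|\le1$ for every sign $\varepsilon\in\mathcal S$. Hence $m$ is a finitely additive probability. Define
$$\Lambda_\omega=\{g\in\mathcal S:F_q(g)G_q(g)\ge0\text{ for all }q\in\Pi_0\}.$$
This set contains $1$ by (1). It is invariant under scalars, and its intersection with each finite-dimensional subspace is closed. It is invariant under signs because $F_q(\varepsilon g)=F_{\varepsilon q}(g)$ and $G_q(\varepsilon g)=G_{\varepsilon q}(g)$.

We show that it is also invariant under $\rho g=g-2m(g)1$. With $S_g=TgT^{-1}$, we have
$$F_{V_Bq}(g)=F_q(g)-2S_g(\chi_BTv)(\omega),$$
$$G_{V_Bq}(g)=G_q(g)-2S_g^*(\chi_BT^\sharp\xi)(\omega).$$
Apply Lemma 3.2 to $Tv$, $T^\sharp\xi$ and the operators $S_{\chi_C}$, where $C$ runs over a finite partition in $\mathcal A$. There are only countably many choices of $q$ and of the partition. So, outside one null set, for every $q\in\Pi_0$ and $g\in\mathcal S$ there are sets $B_j\in\mathcal B$ such that
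$$F_{V_{B_j}q}(g)\to F_q(g)-2m(g)F_q(1)=F_q(\rho g),$$
$$G_{V_{B_j}q}(g)\to G_q(g)-2m(g)G_q(1)=G_q(\rho g).$$
Since $V_{B_j}q\in\Pi_0$, it follows that $\rho\Lambda_\omega\subset\Lambda_\omega$.

*Step 3: proportionality.* By Step 1, at almost every $\omega$ at least one of $F_p,G_p$ is nonzero on the indicators of infinitely many disjoint members of $\mathcal A$. Call that functional $F$ and the other one $G$.

Let $(\kappa_k)$ be successively finer finite partitions generating $\mathcal A$. The number of cells $C\in\kappa_k$ with $F(\chi_C)\ne0$ tends to infinity. On the other hand, apply (3) to $C\mapsto(T\chi_Cp)|_W$. For almost every $\omega$ and every $\delta>0$, the number of cells with $|F(\chi_C)|\ge\delta$ is bounded along a subsequence.

All hypotheses of Lemma 4.2 are therefore satisfied. Hence $F_p$ and $G_p$ are linearly dependent, and
$$[Thp,Th'p](\omega)=F_p(h)G_p(h')-F_p(h')G_p(h)=0 .\qquad∎$$

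## 6. The identity holds for every isometry

We now assume that $X$ is transitive.

**Lemma 6.1.** *Let $N$ be a $\sigma$-finite set and $T\in\operatorname{Iso}(X)$. There is $R\in\operatorname{Iso}(X)$ such that, for every $n$, both $Rz_n$ and $TRz_n$ are nonzero a.e. on $N$.*

*Proof.* For a piece $W$, the set of $x\in X$ that are nonzero a.e. on $W$ equals
$$\bigcap_j\bigcup_k\Big\{x:\int_W(1-k|x|)^+\,d\mu<1/j\Big\}.$$
This $G_\delta$ set is dense, since for any $x$ it contains $x+te$ for all but countably many $t$. Hence the set $D$ of vectors that are nonzero a.e. on $N$ is a dense $G_\delta$ in $X$.

Since $X$ is separable, $\operatorname{Iso}(X)$ is a Polish group in the strong operator topology. Let $(R_j)$ be dense in it. By Baire's theorem, there is a nonzero $x_0\in\bigcap_jR_j^{-1}D$. Then $\{R:Rx_0\in D\}$ is a $G_\delta$ set containing every $R_j$, so it is comeagre.

By transitivity, for each $x\ne0$ the set $\{R:Rx\in D\}$ is a right translate of this set. The set $\{R:TRx\in D\}$ is in turn a left translate of $\{R:Rx\in D\}$. Intersect these comeagre sets for $x=z_1,z_2,\dots$. ∎

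To remove the support condition on $p$ in Proposition 5.1, we parametrize norming pairs by nearest points, following an idea of Minty [12].

Let $M$ be $\sigma$-finite and let $\lambda:M\to(0,\infty)$ be measurable. In the Hilbert space $H=L_2(M,\lambda^{-1}\mu)$, consider the closed convex set
$$\mathcal K=\{v\in H:\|v\|_E\le1\}.$$
Let $P_{\mathcal K}$ be the nearest-point map onto it.

**Lemma 6.2.** *(a) Suppose that $f$ is supported in $M$, $f>0$ on $M$, $f\in E$ and $f/\lambda\in Z$. Then $f\in H$, and $v=P_{\mathcal K}f$ satisfies $0\le v\le f$ and $(v,(f-v)/\lambda)\in\Pi$.*

*(b) Let $p=(u,\psi)\in\Pi$, where $\|u\|_E=1$ and $\psi\ne0$ is supported in $M$. There are pairs $q_k=(v_k,\xi_k)\in\Pi$, supported in $M$, with $|v_k|+|\xi_k|>0$ on $M$ and $q_k\to\chi_Mp$ a.e. The sequences $(v_k)$ and $(\xi_k)$ are dominated in $E$ and $Z$, respectively.*

*Proof.* (a) We have $\|f\|_H^2=\langle f,f/\lambda\rangle<\infty$. The function $v^+\wedge f$ belongs to $\mathcal K$ and is at least as close to $f$ as $v$ is. Hence $0\le v\le f$, and $\xi=(f-v)/\lambda$ is a nonnegative element of $Z$.

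The nearest-point inequality says that $\langle w,\xi\rangle\le\langle v,\xi\rangle$ for all $w\in\mathcal K$. If $w\ge0$ is in the unit ball of $E$, then $w\wedge nf\in\mathcal K$ and $w\wedge nf\uparrow\chi_Mw$. Therefore $\|\xi\|_Z\le\langle v,\xi\rangle$. As $\|v\|_E\le1$, the pair $(v,\xi)$ is norming.

(b) The pair $\chi_Mp$ is norming and $\|\chi_Mu\|_E=1$. Replacing $p$ by $\chi_Mp$ and multiplying by a sign, we may assume that $u,\psi\ge0$ are supported in $M$. Choose $\theta\ge0$ in $Z$ with support $M$. On $M$, put
$$\bar u=u+\chi_{\{u=0\}},\qquad\bar\psi=\psi+\theta\chi_{\{\psi=0\}},\qquad\lambda=\bar u/\bar\psi,$$
$$f=u+\lambda\psi,\qquad f_k=f+\bar u/k .$$
Then $0<f_k\le3\bar u$ and $f_k/\lambda\le3\bar\psi$. Also $\bar u\in H$, so $f_k\to f$ in $H$. Since $\langle w-u,\psi\rangle\le0$ for $w\in\mathcal K$, we have $P_{\mathcal K}f=u$.

Put $v_k=P_{\mathcal K}f_k$ and $\xi_k=(f_k-v_k)/\lambda$. By (a), these are norming pairs dominated by $(3\bar u,3\bar\psi)$, and $v_k+\lambda\xi_k>0$ on $M$. The map $P_{\mathcal K}$ is continuous, so a subsequence converges a.e. to $(u,\psi)$. ∎

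**Proposition 6.3.** *For every $T\in\operatorname{Iso}(X)$, every $p\in\Pi$ and all $h,h'\in L_\infty(\Omega)$,*
$$[Thp,\,Th'p]=0\quad\text{a.e.}\tag{6}$$

*Proof.* Write $p=(u,\psi)$. We may assume that $\|u\|_E=1$ and $\psi\ne0$. Fix a piece $W$; we prove (6) on $W$.

By Lemma 2.2(b), there is a $\sigma$-finite set $N$, containing $W$ and the support of $\psi$, with $\chi_WT=\chi_WT\chi_N$. Multiplying $h,h'$ by $\chi_N$ does not change (6) on $W$. So assume that $h,h'\in L_\infty(N)$.

Take $R$ from Lemma 6.1. Choose a $\sigma$-finite set $M$ such that
$$\chi_NS=\chi_NS\chi_M,\qquad S^*\chi_N=\chi_MS^*\chi_N\qquad\text{for }S\in\{R,TR\}.\tag{7}$$

Let $q=(v,\xi)\in\Pi$ be supported in $M$, with $|v|+|\xi|>0$ on $M$. Define
$$L=\{r\in E\times\chi_MZ:\ [r,q]=0\text{ a.e.}\}.$$
A pair $r\in E\times\chi_MZ$ lies in $L$ exactly when $\sigma(r,aq)=0$ for all $a\in L_\infty(\Omega)$. Moreover,
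$$\sigma(r,r')=0\qquad(r,r'\in L).\tag{8}$$
Indeed, on $M$ both pairs are pointwise multiples of the nonzero vector $q(\omega)\in\mathbb R^2$, and off $M$ their second components vanish.

*Claim: if $S\in\{R,TR\}$ and $g\in L_\infty(N)$, then the operator $J=S^{-1}gS$ on $E\times Z$ maps $L$ into $L$.*

By (7), the range of $J$ lies in $E\times\chi_MZ$. Also
$$\sigma(Jr,r')=\int g\,[Sr,Sr']\,d\mu=\sigma(r,Jr').\tag{9}$$
Proposition 5.1, applied to $S$ on each piece of $N$, gives $\sigma(J(aq),a'q)=0$ for all bounded $a,a'$. Thus $J(aq)\in L$. For $r\in L$, (8) and (9) now give $\sigma(Jr,aq)=\sigma(r,J(aq))=0$. Hence $Jr\in L$, which proves the claim.

Since $q\in L$, the claim for $S=R$ shows that $r=R^{-1}hRq$ and $r'=R^{-1}h'Rq$ belong to $L$. The claim for $S=TR$, together with (8) and (9), then gives $\int g\,[TRr,TRr']\,d\mu=0$ for all $g\in L_\infty(N)$. In other words,
$$[ThRq,\,Th'Rq]=0\quad\text{a.e. on }N.\tag{10}$$

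The second component of $R^{-1}p$ is $R^*\psi$, which is supported in $M$ by (7). Apply Lemma 6.2(b) to $R^{-1}p$, and use the resulting pairs $q_k$ in (10). By Lemma 2.2(a), both components of $ThRq_k$ converge in $L_1(W)$ to those of $ThR\chi_MR^{-1}p$. By (7), this limit is $Thp$. The same holds for $h'$. Passing to an a.e. convergent subsequence proves (6) on $W$. ∎

## 7. Proof of Theorem A

A complex Banach lattice $Y\oplus iY$, with norm $\|(a^2+b^2)^{1/2}\|_Y$, is a real Banach lattice under the coordinatewise order. Since the parallelogram law characterizes Hilbert spaces over both fields, it suffices to treat real $X$.

If $\dim X<\infty$, average an inner product over the compact group $\operatorname{Iso}(X)$. By transitivity, the resulting Euclidean norm is proportional to the given norm. So assume that $\dim X=\infty$, and use the preceding sections.

Let $\mathcal Q$ be the family of operators
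$$Q=T^{-1}\chi_BT,\qquad T\in\operatorname{Iso}(X),\quad B\subset\Omega\text{ measurable}.$$
Integrating (6) over $B$ gives $\langle Q(hu),h'\psi\rangle=\langle h'u,Q^*(h\psi)\rangle$. Since $h'$ is arbitrary,
$$\psi\,Q(hu)=u\,Q^*(h\psi)\qquad\big(Q\in\mathcal Q,\ (u,\psi)\in\Pi,\ h\in L_\infty(\Omega)\big).\tag{11}$$

Let $\Omega_0$ be the piece belonging to $\mu_0$, and put $\chi_0=\chi_{\Omega_0}$. By the choice of $\mu_0$, we have $(1,\chi_0)\in\Pi$ and $\|\chi_0\|_E=1$. Thus (11) gives
$$Q^*g=\chi_0Qg\qquad(g\in L_\infty(\Omega_0)).\tag{12}$$

Define
$$\mathcal C=\{t\in L_\infty(\Omega_0):\ Q^*(tg)=tQ^*g\ \text{ for all }g\in L_\infty(\Omega_0),\ Q\in\mathcal Q\}.$$
This is an algebra. It contains $\chi_0$ by (12), and it is closed under bounded a.e. convergence by Lemma 2.2(a). Hence $\mathcal C=L_\infty(\Omega_0,\Sigma)$ for the $\sigma$-algebra $\Sigma=\{A\subset\Omega_0:\chi_A\in\mathcal C\}$. For $f\in L_\infty(\Omega_0)$, put
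$$|f|_\Sigma=\big(\mathbb E(f^2\mid\Sigma)\big)^{1/2}.$$

**Step 1. A nonzero element of $X$ cannot vanish on a set $A\in\Sigma$ of positive measure.**

Suppose that $z\in X$ has norm one and vanishes on $A\in\Sigma$. By transitivity, choose $T\in\operatorname{Iso}(X)$ with $Tz=e=1$. For any measurable $B$, the operator $Q=T^{-1}\chi_BT$ satisfies
$$\int_BT^\sharp\chi_A\,d\mu=\langle Qz,\chi_A\rangle=\langle z,Q^*\chi_A\rangle=\langle z,\chi_AQ^*\chi_0\rangle=0 .$$
So $T^\sharp\chi_A=0$, and $A$ is null.

**Step 2. For every $f\in L_\infty(\Omega_0)$,**
$$\|f\|_E=\big\|\,|f|_\Sigma\big\|_E .\tag{13}$$

Use Lemma 6.2(a) with $M=\Omega_0$ and $\lambda=1$, so that $\mathcal K\subset L_2(\Omega_0)$. Suppose first that $f$ is bounded below by a positive constant on $\Omega_0$. Write $P_{\mathcal K}f=tf$, where $0\le t\le1$. Then $(tf,(1-t)f)\in\Pi$.

Apply (11) to this pair with $h=g/f$, where $g\in L_\infty(\Omega_0)$. Using (12), we obtain
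$$(1-t)\,Q^*(tg)=t\,Q^*((1-t)g),$$
which simplifies to $Q^*(tg)=tQ^*g$. Thus $t$ is $\Sigma$-measurable.

Now consider the path
$$f_s=\big((1-s)f^2+s|f|_\Sigma^2\big)^{1/2},\qquad0\le s\le1.$$
It is continuously differentiable in $L_\infty(\Omega_0)$ and uniformly bounded below by a positive constant. By the preceding paragraph, $P_{\mathcal K}f_s=t_sf_s$ with $t_s$ bounded and $\Sigma$-measurable.

The squared distance to a closed convex set $\mathcal K$ in a Hilbert space is differentiable, with gradient $2(I-P_{\mathcal K})$. Therefore
$$\frac{d}{ds}\operatorname{dist}(f_s,\mathcal K)^2=2\int_{\Omega_0}(1-t_s)f_s\frac{df_s}{ds}\,d\mu=\int_{\Omega_0}(1-t_s)\big(|f|_\Sigma^2-f^2\big)\,d\mu=0 .$$
So $f\in\mathcal K$ if and only if $|f|_\Sigma\in\mathcal K$. Applying this to positive multiples of $f$ proves (13) for such $f$.

For general $f$, apply the result to $(f^2+\delta^2\chi_0)^{1/2}$ and let $\delta\to0$, using $\|\cdot\|_E\le\|\cdot\|_\infty$.

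**Step 3. Each $f\in L_\infty(\Omega_0)$ is a limit in $L_2(\Omega_0)$ of bounded functions $x\in X$ with $\|x\|\le\|f\|_E$.**

By Goldstine's theorem, $f$ is a $\sigma(E,Z)$-limit of a net in the ball of $X$ of radius $\|f\|_E$. Since $L_\infty(\Omega_0)\subset Z$, the net converges weakly in $L_1(\Omega_0)$. Taking convex combinations, we get a sequence in the same ball that converges to $f$ in $L_1(\Omega_0)$.

Truncate its terms between $-\|f\|_\infty e$ and $\|f\|_\infty e$. The truncations lie in $X$, have no larger norm, and converge to $f$ in $L_2(\Omega_0)$.

**Step 4. The $\sigma$-algebra $\Sigma$ is trivial.**

Suppose that $A\in\Sigma$ and $0<\mu(A)<1$. Fix $0<\eta<\min\{\mu(A),1-\mu(A)\}$. By a successive approximation in the style of Lusin's theorem, we construct an element of $X$ equal to $\chi_A$ on a large set in $\Sigma$.

We choose bounded functions $x_0,x_1,\ldots\in X$ and decreasing sets $D_n\in\Sigma$, with $D_0=\Omega_0$, so that the remainders $r_n=\chi_A-\chi_0\sum_{j<n}x_j$ satisfy
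$$|r_n|_\Sigma\le2^{-n}\text{ on }D_n,\qquad\|x_n\|\le2^{-n},\qquad\mu(D_n\setminus D_{n+1})<\eta2^{-n-1}.$$

The first condition holds for $n=0$. Suppose that it holds for $n$. By (13), $\|\chi_{D_n}r_n\|_E\le2^{-n}$. By Step 3, there is a bounded $x_n\in X$ with $\|x_n\|\le2^{-n}$ that is as close as we wish to $\chi_{D_n}r_n$ in $L_2(\Omega_0)$. Put
$$D_{n+1}=D_n\cap\{|r_{n+1}|_\Sigma\le2^{-n-1}\}.$$
Since $D_n\in\Sigma$, Chebyshev's inequality gives
$$\mu(D_n\setminus D_{n+1})\le4^{n+1}\int_{D_n}(r_n-x_n)^2\,d\mu .$$
A sufficiently close choice of $x_n$ completes the induction.

Let $z=\sum_nx_n\in X$ and $D=\bigcap_nD_n\in\Sigma$. Then $\mu(\Omega_0\setminus D)\le\eta$. Since $\int_Dr_n^2\le4^{-n}$, we have $z=\chi_A$ on $D$. Thus $z\ne0$, while $z$ vanishes on the set $D\setminus A\in\Sigma$, which has positive measure. This contradicts Step 1.

**Step 5. Conclusion.**

Since $\Sigma$ is trivial and $\|\chi_0\|_E=1$, identity (13) says that
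$$\|f\|_E=\|f\|_{L_2(\Omega_0)}\qquad(f\in L_\infty(\Omega_0)).$$
Bounded functions are dense in $X$, and $\|\chi_0x\|_E\le\|x\|$. Hence restriction defines a contraction $j:X\to L_2(\Omega_0)$.

By Step 3, $j$ maps the unit ball of $X$ onto a dense subset of the unit ball of $L_2(\Omega_0)$. As in the proof of the open mapping theorem, it therefore maps the open unit ball onto the open unit ball. By Step 1 with $A=\Omega_0$, it is injective. So $j$ is an isometry of $X$ onto $L_2(\Omega_0)$. ∎

## 8. Proof of Corollary B

We adapt the separable reduction for microtransitive spaces (see [4, 5]) to sublattices. As before, we may regard $X$ as a real lattice, and we may assume that $\dim X\ge2$. The orbits are open in the connected unit sphere, so $X$ is transitive. Let $\delta_n>0$ correspond to $\varepsilon=2^{-n}$ in the definition of microtransitivity.

Fix $x,y\in X$. There are a separable closed sublattice $Y$ containing $x,y$, a countable dense subset $D$ of its unit sphere, and a countable group $\Gamma\subset\operatorname{Iso}(X)$ preserving $Y$, such that:

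1. for all $a,b\in D$, some $T\in\Gamma$ satisfies $Ta=b$;
2. if moreover $\|a-b\|<\delta_n$, then $T$ can be chosen with $\|T-I\|<2^{-n}$.

To construct them, start with the closed sublattice generated by $x,y$. At each stage, enlarge $D$ to a countable dense subset of the current sphere and adjoin to $\Gamma$ the countably many isometries required. Then pass to the closed sublattice generated by the $\Gamma$-images of the current sublattice. After countably many stages, let $Y$ be the closure of the union of these sublattices.

Given a unit vector $a\in Y$, choose $a_n\in D$ with $a_n\to a$ and $\|a_n-a_{n+1}\|<\delta_n$. Choose $T_n\in\Gamma$ with $T_na_n=a_{n+1}$ and $\|T_n-I\|<2^{-n}$. The products $T_n\cdots T_1$ and their inverses converge in operator norm. The limit restricts to an isometry of $Y$ carrying $a_1$ to $a$.

Together with property 1, this shows that $Y$ is transitive. By Theorem A, $Y$ is a Hilbert space. Hence $x,y$ satisfy the parallelogram law, and $X$ is a Hilbert space. ∎

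## References

1. S. Banach, *Théorie des opérations linéaires*, Warsaw, 1932.
2. J. Becerra Guerrero and A. Rodríguez-Palacios, *Transitivity of the norm on Banach spaces*, Extracta Math. 17 (2002), 1–58.
3. F. Cabello Sánchez, *Wheeling around Mazur rotations problem*, Trans. Amer. Math. Soc. 376 (2023), 2213–2235.
4. F. Cabello Sánchez, S. Dantas, V. Kadets, S. K. Kim, H. J. Lee and M. Martín, *On Banach spaces whose group of isometries acts micro-transitively on the unit sphere*, arXiv:1906.09279.
5. F. Cabello Sánchez, V. Ferenczi and B. Randrianantoanina, *On Mazur rotations problem and its multidimensional versions*, arXiv:2012.08344.
6. J. Diestel and J. J. Uhl, *Vector Measures*, American Mathematical Society, 1977.
7. P. Greim, J. E. Jamison and A. Kamińska, *Almost transitivity of some function spaces*, Math. Proc. Cambridge Philos. Soc. 116 (1994), 475–488.
8. T. Guo and J. Huang, *Characterization of surjective isometries: the real case*, arXiv:2608.24567.
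9. N. J. Kalton and B. Randrianantoanina, *Surjective isometries on rearrangement-invariant spaces*, Quart. J. Math. Oxford 45 (1994), 301–327.
10. N. J. Kalton and G. V. Wood, *Orthonormal systems in Banach spaces and their applications*, Math. Proc. Cambridge Philos. Soc. 79 (1976), 493–510.
11. P. Meyer-Nieberg, *Banach Lattices*, Springer, 1991.
12. G. J. Minty, *Monotone (nonlinear) operators in Hilbert space*, Duke Math. J. 29 (1962), 341–346.
13. B. Randrianantoanina, *Isometries of Hilbert space valued function spaces*, arXiv:math/9411210.
14. B. Randrianantoanina, *A note on Banach–Mazur problem*, arXiv:math/0110202.
15. A. Skorik and M. Zaidenberg, *On isometric reflexions in Banach spaces*, Mat. Fiz. Anal. Geom. 4 (1997).
16. J. Talponen, *Convex-transitive characterizations of Hilbert spaces*, arXiv:0705.2526.
17. M. Zaidenberg, *A representation of isometries on function spaces*, Mat. Fiz. Anal. Geom. 4 (1997).
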